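\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{External rays that land on Cremer points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor asked whether an external ray can land on a Cremer point, and McMullen asked whether a Cremer Julia set can contain a biaccessible point. We show that both can happen. On the boundary of every hyperbolic component of the family $z^d+c$, uncountably many rays land on the indifferent periodic point as soon as the continued fraction entries of its rotation number grow fast enough. The proof uses the covering structure of the horn map, on which Chéritat built his near parabolic renormalization.
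\end{abstract}

\maketitle

\tableofcontents

Notations: We write $B(0,r)$ for the Euclidean disk of radius $r$, $]a,b[$ for an open interval, and $E(w)=e^{2\pi i w}$. Angles belong to $\R/\Z$.

Conventions: A map $g$ is a \emph{covering over} $Y$ if $g:g^{-1}(Y)\to Y$ is an unramified covering. A sequence of compact paths \emph{converges} if it does so uniformly after reparameterization.

\section{Introduction}

The main theorem is stated in Section~\ref{ss:main}, after some history and a review of the classical tools.

\subsection{Cremer points and external rays}

Let $f_c(z)=z^d+c$ with $d\geq 2$. A periodic point of multiplier $e^{2\pi i\alpha}$, with $\alpha$ irrational, is a \emph{Cremer point} if it lies in the Julia set. Equivalently, it is not linearizable. The Julia set is then connected, but by a theorem of Douady and Sullivan it is not locally connected, so a given external ray has no reason to land. By the snail lemma, no periodic ray lands on a Cremer point \cite[\S 18]{Mi06}. A point on which at least two rays land is called \emph{biaccessible}.

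The following questions date from the 1990s. The first two are in Milnor's list \cite{Mi92}. The third is due to McMullen, see \cite{SZ}.
\begin{itemize}
\item Can an external ray land on a Cremer point?
\item How many components remain when the Cremer point is removed from the Julia set? Are there countably many?
\item Can a Cremer Julia set contain a biaccessible point?
\end{itemize}

\subsection{What was known?}

Schleicher and Zakeri \cite{SZ} proved that, for a quadratic polynomial with a Cremer fixed point, only this point and its iterated preimages can be biaccessible. They left open whether they ever are. Kiwi \cite{Ki} showed that when a Cremer fixed point is a limit of cycles, some critical point is not the landing point of any ray. Blokh, Buff, Chéritat and Oversteegen \cite{BBCO} found Cremer polynomials with many rays of degenerate impression. These rays land elsewhere than on the Cremer point.

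The closest earlier work is by Sørensen \cite{So}. By repeated parabolic perturbations he obtained a ray that accumulates both on the Cremer point and on its other preimage. We borrow from him the scheme of repeated perturbations. The description of limits of rays by Lavaurs maps is not new either: see Lavaurs \cite{La}, Kapiamba \cite{Ka}, and Petersen and Zakeri \cite{PZ}.

Recent progress concerns the postcritical set. Cheraghi \cite{Ch} proved that it is a Cantor bouquet for quadratic Cremer polynomials of high type. A priori bounds for all rotation numbers were obtained by Dudko and Lyubich \cite{DL}, and extended to bubbles by Dudko and Lim \cite{DLi} and to several critical points by Dudko, Luo and Zhang \cite{DLZ}. We use none of these bounds. We know of no earlier example, in any degree, of a ray landing on a Cremer point.

\subsection{Arcs of indifferent cycles}

Fix $d\geq2$ and $k\geq 1$. An \emph{arc of indifferent cycles} is a continuous map $\alpha\in\,]0,1[\,\mapsto(c(\alpha),z(\alpha))$ such that $z(\alpha)$ has period $k$ and multiplier $e^{2\pi i\alpha}$ for $f_{c(\alpha)}$. The boundary of a hyperbolic component is the closure of finitely many curves $\alpha\mapsto c(\alpha)$ of this kind.

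Given an arc, we move the periodic point to the origin and let
\[F_\alpha(z)=f_{c(\alpha)}^k\big(z+z(\alpha)\big)-z(\alpha).\]
This is a monic polynomial of degree $D=d^k$. Its filled Julia set $K_\alpha$ is connected and lies in $\ov B(0,4)$. Let $\Omega_\alpha=\C\setminus K_\alpha$, and let $\phi_\alpha:\Omega_\alpha\to\{|\zeta|>1\}$ be the Böttcher coordinate tangent to the identity at infinity. The ray of angle $t$ is the curve
\[R_{\alpha,t}(s)=\phi_\alpha^{-1}(e^{s+2\pi i t}),\qquad s>0 .\]
It satisfies $F_\alpha(R_{\alpha,t}(s))=R_{\alpha,Dt}(Ds)$ and depends continuously on $(\alpha,t,s)$. The set of pairs $(\alpha,z)$ with $z\in\Omega_\alpha$ is open.

\subsection{A reminder about parabolic points}\label{ss:parab}

Let $p/q\in\,]0,1[$ be irreducible, so that $q\geq 2$, and let $F=F_{p/q}$. Let $P$ be the forward orbit of the critical value of $f_{c(p/q)}$, translated by $-z(p/q)$. It contains the critical values of all iterates of $F$. It lies in the immediate basins of the parabolic cycle and accumulates only on that cycle. In particular $0\notin P$.

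The map $F^q$ has $q$ attracting and $q$ repelling petals at $0$. Choose a repelling one. The extended inverse Fatou coordinate $\Psi:\C\to\C$ satisfies
\[\Psi(w+1)=F^q(\Psi(w)).\]
It maps a left half plane injectively onto the petal, and tends to $0$ as $\Re w\to-\infty$. It maps an upper half plane into the immediate basin $A$ of one neighboring attracting petal, and a lower half plane into that of the other.

The attracting Fatou coordinate $\Phi:A\to\C$ satisfies $\Phi\circ F^q=\Phi+1$. It maps a petal $\cP\subset A$, which every orbit of $A$ enters, bijectively onto a right half plane. The map $F^q:A\to A$ has a single critical value $v$, and $P\cap A$ is the orbit of $v$ under $F^q$.

\begin{theorem}[folk.]\label{thm:folk}
In this setting:
\begin{enumerate}
\item Exactly $q$ rays land on $0$, one through each repelling petal. The map $F$ permutes them with rotation number $p/q$.
\item The map $\Phi$ is a covering over $\C\setminus(\Phi(v)+\Z)$. The map $\Psi$ is a covering over $\C\setminus\ov P$, and its critical values lie in $P$.
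\end{enumerate}
\end{theorem}

For the first point see \cite[Theorem 18.13]{Mi06}, together with \cite{Mi00} for $d=2$ and \cite{EMS} for all $d$. For the second see \cite[Proposition 2]{BE}.

Let $U$ be the component of $\Psi^{-1}(A)$ that contains an upper half plane. The \emph{horn map} is
\[h=\Phi\circ\Psi:U\to\C .\]
It commutes with $w\mapsto w+1$. We choose the additive constant in $\Phi$ so that $h(w)-w\to0$ as $\Im w\to+\infty$.

\subsection{Parabolic implosion}

Let $p',q'$ be such that $p'q-pq'=1$ and $1\leq q'\leq q$. For $a\in\N$ large, let
\[Q=aq+q',\qquad \alpha_a=\frac{ap+p'}{Q},\qquad F_a=F_{\alpha_a}.\]
Then $q\alpha_a-p=1/Q$, and $F_a^Q$ is tangent to the identity at $0$. We need the theory of perturbed Fatou coordinates for this sequence only. See \cite{La} and \cite{Sh00} for one petal, and \cite[\S4, \S7 and Appendix]{Sh98} and \cite{Ou} for $q$ petals.

\begin{theorem}[Lavaurs, Shishikura]\label{thm:impl}
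There are constants $N_0$ and $\eta$ and, for $a$ large, holomorphic maps $\Psi_a$ and $h_a$ with the following properties as $a\to+\infty$.
\begin{enumerate}
\item\label{i:psi} The map $\Psi_a$ is defined for $\Re w>N_0-a$ and satisfies $\Psi_a(w+1)=F_a^q(\Psi_a(w))$. It converges to $\Psi$ locally uniformly. For fixed $a$, it tends to $0$ when $\Im w\to+\infty$ with $\Re w$ bounded.
\item\label{i:h} The map $h_a$ commutes with $w\mapsto w+1$. It is eventually defined, and converges uniformly to $h$, on $\{\Im w>\eta\}$ and on each compact subset of $U$. For fixed $a$, $h_a(w)-w\to0$ as $\Im w\to+\infty$. On these sets, in any bounded range of $\Re w$ and for $a$ large,
\[F_a^Q\circ\Psi_a=\Psi_a\circ h_a .\]
\item\label{i:lav} The map $F_a^Q$ converges to $\Psi\circ\Phi$ locally uniformly on $A$.
\item\label{i:gate} For every $\delta>0$ and every compact set $Y\subset A$ there is $N$ such that, for all large $a$,
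\begin{align*}
|\Psi_a(w)|&<\delta\quad\text{if } N-a\leq\Re w\leq -N,\\
|F_a^{qj}(z)|&<\delta\quad\text{if } z\in Y\text{ and } N\leq j\leq a-N .
\end{align*}
\end{enumerate}
\end{theorem}

The small region described by the last point is called the \emph{gate}.

\subsection{Chéritat: working with the structure of the horn map}

There is no usable formula for $h$, but the way it covers its range is known: modulo $\Z$ it has a single critical value and no finite asymptotic value. This was observed by Shishikura \cite{Sh00} and by Lanford and Yampolsky \cite{LY}. Chéritat \cite{Che} builds a renormalization invariant class in every degree from this structure, in two moves. First he slits the range along an invariant curve that starts at the critical value, the \emph{principal curve}, and uses the preimages of the slit to confine the parabolic basin. Then, since only a compact part of the structure is involved, he shows that the conclusion survives perturbation.

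We make the same two moves to confine a different object, namely a path in the basin of infinity. We do not need the invariant class itself. In exchange, our constants depend on $p/q$.

\subsection{Main Theorem}\label{ss:main}

For irrational $\alpha$, let $a_n$ be the entries of its continued fraction and $p_n/q_n$ its convergents, so that $q_{n+1}=a_{n+1}q_n+q_{n-1}$. Let $\nu_n$ be the uniform probability measure on the $q_n$ angles whose rays land on $0$ for $F_{p_n/q_n}$.

\begin{mainthm}
For every arc of indifferent cycles there is a function $M:\N\to\N$ with the following property. Let $\alpha\in\,]0,1[$ be irrational and assume that $a_{n+1}\geq M(q_n)$ for all large $n$. Then:
\begin{enumerate}
\item\label{m:1} The point $z(\alpha)$ is a Cremer point of $f_{c(\alpha)}$, and the set of angles whose rays land on it contains a Cantor set.
\item\label{m:2} The measures $\nu_n$ converge weakly to a measure $\nu$, and for $\nu$-almost every angle the ray lands on $z(\alpha)$.
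\item\label{m:3} The Julia set minus $z(\alpha)$ has uncountably many connected components.
\end{enumerate}
\end{mainthm}

These rotation numbers form an uncountable dense set. The boundaries of hyperbolic components are dense in the boundary of the connectedness locus. With the theorem of \cite{SZ}, this gives:

\begin{corollary}
For every $d\geq2$, the parameters $c$ for which uncountably many rays land on a Cremer point of $z^d+c$ are dense in the boundary of the connectedness locus. For a dense set of $\alpha$, the origin is a Cremer point of $e^{2\pi i\alpha}z+z^2$, and the biaccessible points of its Julia set are exactly the origin and its iterated preimages.
\end{corollary}

\noindent\textbf{Remark.} The function $M$ is not explicit. We do not decide whether \emph{every} Cremer point is the landing point of a ray.

\section{Picturing the construction}

This section is informal and the proof does not rely on it.

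Look at the plane on which $\Psi$ is defined. The basin of infinity appears there as a roughly horizontal band, which contains the lift $\wt r$ of the ray landing on $0$. Above the band lies $U$. The lifts of the principal curve hang from $+i\infty$ like the teeth of a comb, and end at the critical values of $h$.

On the complement of the comb, one branch $G$ of $h^{-1}$ pushes every point up between two teeth. The curves $G(\wt r)$, $G^2(\wt r)$, \dots\ are strung together into a chain that climbs from the band to $+i\infty$. Each link is attached to the previous one through a preimage of the parabolic point, which we call a junction.

For $F$, this chain is useless: apart from its bottom, it lies in the filled Julia set. For $F_a$, each link escapes, and each junction becomes a copy of the gate, through which the basin of infinity passes. The chain is then a true path in the basin, of bounded width. Translated far to the left, it becomes a very small path in the dynamical plane, going from the old ray to $0$. So a ray that lands on $0$ for $F$ is shadowed \emph{all the way to its end} by rays that land on $0$ for $F_a$.

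\section{Proof}

\subsection{Outline}

The theorem follows from repeated use of the next statement.

\begin{proposition}\label{prop:step}
Let $p/q\in\,]0,1[$, let $p'q-pq'=\pm1$ with $1\leq q'\leq q$, and let $\alpha_a=(ap+p')/(aq+q')$. Let $t$ be an angle such that $R_{p/q,t}$ lands on $0$, and let $\epsilon>0$. There is $N$ such that, for all large $a$, at least $a-N$ angles $t'$ satisfy the following: the ray $R_{\alpha_a,t'}$ lands on $0$, $|t'-t|<\epsilon$, and
\[\sup_{0<s\leq1}\big|R_{\alpha_a,t'}(s)-R_{p/q,t}(s)\big|<\epsilon .\]
\end{proposition}

Complex conjugation sends an arc of indifferent cycles to another one and exchanges the two signs. So we assume $p'q-pq'=1$. There are two steps.
\begin{enumerate}
\item For the unperturbed map, we build a compact path whose preimages under a branch of $h$ form a chain going to $+i\infty$.
\item For the perturbed map, we show that this chain is approximated inside the basin of infinity. We then replace paths by rays.
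\end{enumerate}

We use the notation of Section~\ref{ss:parab}, for the repelling petal through which $R_{p/q,t}$ lands. Write $\Omega=\Omega_{p/q}$, $\Omega_a=\Omega_{\alpha_a}$, and for $\tau\in\R$ let
\[r(\tau)=R_{p/q,t}(D^{q\tau}),\qquad r_a(\tau)=R_{\alpha_a,t}(D^{q\tau}).\]
Since $D^qt=t$, we have $F^q(r(\tau))=r(\tau+1)$ and $F_a^q(r_a(\tau))=r_a(\tau+1)$. The end of $r$ lies in the repelling petal. So there is a curve $\wt r:\R\to\C$ with
\[\Psi\circ\wt r=r,\qquad \wt r(\tau+1)=\wt r(\tau)+1 .\]

\subsection{Toolkit}

Both lemmas of this section are classical in substance.

\begin{lemma}\label{lem:conn}
The set $\wt\Omega=\Psi^{-1}(\Omega)$ is connected.
\end{lemma}

\begin{proof}
This set lies in a horizontal strip, and $\Psi:\wt\Omega\to\Omega$ is a covering. Let $W$ be a component. If $W\to\Omega$ had finite degree, then $W$ would be a punctured disk. Since $W$ lies in a strip, the puncture would be a point of $\C$, hence a pole of $\Psi$. So the degree is infinite, and $\log\phi_{p/q}\circ\Psi$ is an isomorphism from $W$ to the right half plane.

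The function $u=\log|\phi_{p/q}\circ\Psi|$, extended by $0$, is subharmonic. It is unbounded on each component and satisfies $u(w+1)=D^qu(w)$. After the substitution $w=\kappa\log\zeta$ with $\kappa$ large, it becomes a subharmonic function of finite order on $\C$. By the Denjoy--Carleman--Ahlfors theorem, there are finitely many components. Hence $W+j=W$ for some $j\geq1$.

In the coordinate $\log\phi_{p/q}\circ\Psi$, the translation by $j$ is an affine map of ratio $D^{qj}$, which preserves a horizontal half line. This gives a curve in $W$, invariant under the translation by $j$, whose image by $\Psi$ is a ray landing on $0$ through our petal. By Theorem~\ref{thm:folk} this ray is $r$. As $\Psi$ is injective on a left half plane, the curve is $\wt r$. So every component contains $\wt r$.
\end{proof}

\begin{lemma}\label{lem:lind}
There are absolute constants $C_0,c_0,\delta_0>0$ such that the following holds for $\delta<\delta_0$. Let $\sigma$ be a path in $\Omega_\alpha\cap B(0,\delta)$ that tends to $0$. Then a lift of $\sigma$ to the coordinate $\log\phi_\alpha$ tends to a point $2\pi i t'$, and the ray $R_{\alpha,t'}$ lands on $0$. The diameter $\ell$ of the lift satisfies $\ell\leq C_0\delta^{c_0}$, and
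\[|R_{\alpha,t'}(s)|\leq C_0\delta^{c_0}\quad\text{for }0<s\leq\ell .\]
\end{lemma}

\begin{proof}
The existence of $t'$ and the landing are theorems of Koebe and Lindelöf, see \cite[\S17]{Mi06}. The function $e^{-u}\phi_\alpha^{-1}(e^u)$ is bounded by $4$ on $\Re u>0$, and by $\delta$ on the lift. The lift meets every circle of center $2\pi it'$ and radius less than $\ell/3$. By Hall's lemma on circular projections \cite[Chapter 12]{Du}, its harmonic measure at $2\pi it'+s$ is at least an absolute constant $c_1>0$ when $s\leq \ell$. The two constants theorem gives $|R_{\alpha,t'}(s)|\leq 4e^s\delta^{c_1}$.

On the other hand $0\in K_\alpha$, and by Koebe's theorem the distance from $R_{\alpha,t'}(s)$ to $K_\alpha$ is at least $c_2s^2$ for $s\leq1$. Taking $s=\min(\ell,1)$ bounds $\ell$, and the lemma follows.
\end{proof}

\subsection{Step 1: a chain for the horn map}\label{ss:step1}

\subsubsection{The principal curve}

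Theorem~\ref{thm:folk} and the inclusion $\Phi(P\cap A)\subset\Phi(v)+\Z$ show that $h$ is a covering over $\C\setminus(\Phi(v)+\Z)$. The domain $U$ is disjoint from the periodic curve $\wt r$, so it lies above it. Hence $\wh U=E(U)\cup\{0\}$ is a \emph{bounded} open set. Define $\cH:\wh U\to\C$ by $\cH\circ E=E\circ h$ and $\cH(0)=0$. Then $\cH'(0)=1$, the map $\cH$ vanishes only at $0$, and it is a covering over $\C\setminus\{0,\wh v\}$, where $\wh v=E(\Phi(v))$.

The next lemma is in \cite{Che} for $q=1$. The proof is Fatou's argument.

\begin{lemma}\label{lem:ppal}
We have $\cH(Z)=Z+bZ^2+\dots$ with $b\neq0$. There is a simple arc $L\subset\wh U$ from $\wh v$ to $0$, tangent at $0$ to the attracting axis, such that $\cH(L)\subset L$.
\end{lemma}

\begin{proof}
The identity of a bounded set is not a covering over $\C\setminus\{0,\wh v\}$, so $\cH$ has petals at $0$. Let $\psi$ be an inverse attracting Fatou coordinate for one of them. It is univalent on a half plane $\Re u>x$, with values in $\wh U\setminus\{0\}$. If its image does not contain $\wh v$, then a branch of $\cH^{-1}$ extends $\psi$ univalently to $\Re u>x-1$. This process must stop, because $\wh U$ is bounded. So $\wh v=\psi(u_0)$ for some $u_0$.

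Thus the orbit of $\wh v$ converges to $0$ through every attracting petal. There is therefore only one, and $b\neq0$. Take $L=\psi(u_0+[0,+\infty[)\cup\{0\}$.
\end{proof}

\subsubsection{The inverse branch}

In the coordinate $X=-1/(bZ)$, the local inverse of $\cH$ at $0$ is $X\mapsto X-1+O(1/X)$. Choose $X_0$ so large that the error is less than $1/4$ for $|X|\geq X_0$, and that the petal $\Pi=\{\Re X<-X_0\}$ is disjoint from $L$ and lies in $B(0,e^{-2\pi(\eta+1)})$. Let $\wt\Pi$ be a component of $E^{-1}(\Pi)$. It lies in a vertical half strip.

Let
\[V=E^{-1}(\C\setminus L).\]
This is the universal cover of the punctured disk $\C\setminus L$, so it is connected and simply connected. It contains $\C\setminus U$, and $h$ is a covering over it. Let $G:V\to U$ be the branch of $h^{-1}$ that lifts the local inverse of $\cH$ and preserves $\wt\Pi$. It is univalent, and $G(V)\subset V$ because $\cH(L)\subset L$.

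\begin{lemma}\label{lem:G}
The branch $G$ has the following properties.
\begin{enumerate}
\item\label{g:1} For every compact set $Y\subset V$, we have $G^n(Y)\subset\wt\Pi$ for $n$ large.
\item\label{g:2} For every $w\in V$, we have $G(w+1)\neq G(w)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_0\in\wt\Pi$ and $w_n=G^n(w_0)$. The sequence $E(w_n)$ tends to $0$ along the repelling axis. So $\wt\Pi$ contains the disk of center $w_n$ and radius $1/8$ for $n$ large. Also $w_{n+1}-w_n\to0$. The maps $G^n$ are univalent on $V$, so by Koebe's distortion theorem the diameter of $G^n(Y\cup\{w_0\})$ is $O(|w_{n+1}-w_n|)$. This proves the first point.

Both $G$ and $G(\cdot+1)-1$ are branches of $h^{-1}$ on $V$. If they agree at one point, they agree everywhere. Then the local inverse of $\cH$ extends from $\Pi$ to a single valued branch on $\C\setminus L$. It is also single valued near $0$. The fundamental group of $\C\setminus\{0,\wh v\}$ is generated by a loop around $L$ and a small loop around $0$. So this branch extends to $\C\setminus\{0,\wh v\}$. It is bounded, hence constant, which is absurd.
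\end{proof}

\subsubsection{The junction}

The curve $\wt r$ lies in $V$. Let
\[y=\wt r(0),\qquad w(\tau)=G(\wt r(\tau))\quad(\tau\geq0).\]
Choose $m\in\N$ so large that $\Psi(w(0)+m)\in\cP$ and $\wt r(\tau)+m\in\Phi(\cP)$ for all $\tau\geq0$. Let $\rho(\tau)$ be the point of $\cP$ with $\Phi(\rho(\tau))=\wt r(\tau)+m$. Then
\[\rho(\tau+1)=F^q(\rho(\tau)),\qquad \rho(\tau)\underset{\tau\to+\infty}\longrightarrow0 .\]
The curve $\wt r$ avoids $\Phi(v)+\Z$, so $\rho$ avoids $P$. By uniqueness of lifts under $\Phi$,
\[\Psi(w(\tau)+m)=\rho(\tau).\]

\begin{lemma}\label{lem:junction}
As $\tau\to+\infty$, $w(\tau)$ tends to a point $w_*\in\C$.
\end{lemma}

\begin{proof}
For $n\geq0$ let $z_n(\tau)=\Psi(w(\tau)+m-n)$. The polynomial $F^{qn}$ sends this curve to $\rho$. So $z_n(\tau)$ tends to a point $z_n^*$ with $F^{qn}(z_n^*)=0$.

Suppose $z_n^*\neq0$ for some $n$. This point is in the Julia set, and it is not in the parabolic cycle, whose points are fixed by $F$. So $z_n^*\notin\ov P$. Then $\Psi$ is a covering over a neighborhood of $z_n^*$, and the lift $w(\tau)+m-n$ converges.

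Suppose now that $z_n^*=0$ for all $n$. The curves $z_n(\tau)$ and $z_{n+1}(\tau+1)$ are both lifts of $\rho(\tau+1)$ under $F^{q(n+1)}$. Both tend to $0$, where this polynomial is locally injective. So they agree for $\tau$ large. As $\rho$ avoids $P$, they agree for all $\tau\geq0$. At $\tau=0$ this reads
\[\Psi(w(0)+m-n)=\Psi(w(1)+m-n-1).\]
For $n$ large, both arguments lie in the left half plane where $\Psi$ is injective. Hence $G(y+1)=G(y)+1$, contradicting Lemma~\ref{lem:G}.
\end{proof}

Let $r^+(\tau)=F^{q-q'}(r(\tau+m))$. This ray lands on $0$ as $\tau\to-\infty$. Define a compact path
\[\rho^*=\big(\rho\text{ on }[0,+\infty[\big),\ \text{ then the point }0,\ \text{ then }\big(r^+\text{ on }]-\infty,0]\big).\]
It avoids $P$, hence the critical values of $\Psi$. It has a compact lift under $\Psi$ that starts at $G(y)+m$. Indeed, the lift of $\rho$ ends at $w_*+m$ by Lemma~\ref{lem:junction}, the map $\Psi$ is locally invertible there, and it is a covering over $\Omega$.

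Translate this lift by $-m$. It ends in $\wt\Omega$, so by Lemma~\ref{lem:conn} we can prolong it inside $\wt\Omega$ up to $y$. We obtain
\[\text{a compact path }\gamma\text{ from }G(y)\text{ to }y .\]
It lies in $V$, because its first part lies in $G(V)$ and the rest lies outside $U$. By Lemma~\ref{lem:G}, we can fix $n_0$ such that $G^{n_0}(\gamma)\subset\wt\Pi$.

\subsection{Step 2, I: Opening the junction}

From now on $a$ is large. Let $\wt\Omega_a=\Psi_a^{-1}(\Omega_a)$. Membership in this set is unchanged by integer translations and by $h_a$, within the domains given in Theorem~\ref{thm:impl}.

We will use the following consequence of $\Psi_a\to\Psi$. If $\Psi'$ does not vanish along a compact path $\beta$, then paths converging to $\Psi\circ\beta$ have lifts under $\Psi_a$ that converge to $\beta$.

In particular $r_a|_{[0,1]}$ has a lift $\wt r_a$ that converges to $\wt r|_{[0,1]}$. Let $y_a=\wt r_a(0)$. The points $\wt r_a(1)$ and $y_a+1$ tend to $y+1$ and have the same image under $\Psi_a$, so they are equal. We extend $\wt r_a$ by $\wt r_a(\tau+1)=\wt r_a(\tau)+1$. Wherever it is defined, $\Psi_a\circ\wt r_a$ is then a connected piece of a preimage of $r_a$ that coincides with $r_a$ on $[0,1]$. So it equals $r_a$.

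Since $h_a\to h$, there are branches $G_a$ of $h_a^{-1}$ that converge uniformly to $G$ on a neighborhood of the compact set
\[\wt r([0,1])\cup\gamma\cup G(\gamma)\cup\dots\cup G^{n_0}(\gamma)\ \subset V .\]

\begin{lemma}\label{lem:open}
There are paths $\gamma_a\subset\wt\Omega_a$ from $G_a(y_a)$ to $y_a$ that converge to $\gamma$.
\end{lemma}

\begin{proof}
For $\tau\in[0,1]$ let $\rho_a(\tau)=\Psi_a\big(G_a(\wt r_a(\tau))+m\big)$. This path converges to $\rho|_{[0,1]}$, and by Theorem~\ref{thm:impl}\eqref{i:h}
\begin{equation}\label{eq:rho}
F_a^Q(\rho_a(\tau))=r_a(\tau+m).
\end{equation}
The points $\rho_a(1)$ and $F_a^q(\rho_a(0))$ both tend to $\rho(1)$, and $F_a^Q$ sends both to $r_a(m+1)$. Near $\rho(1)$, the map $F_a^Q$ converges to $\Psi\circ\Phi$, whose derivative does not vanish there. So these two points are equal.

We can therefore extend $\rho_a$ continuously to $[0,+\infty[$ by $\rho_a(\tau+1)=F_a^q(\rho_a(\tau))$. Equation~\eqref{eq:rho} then holds for all $\tau\geq0$. It shows that $\rho_a$ lies in $\Omega_a$ and runs along a single external ray, with a potential proportional to $D^{q\tau}$. As $q(a+1)=Q+q-q'$, it also gives
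\begin{equation}\label{eq:exit}
\rho_a(a+1+\tau)=F_a^{q-q'}(r_a(\tau+m))
\end{equation}
for $\tau\geq0$. Both sides parameterize the same ray in the same way, so \eqref{eq:exit} holds for all $\tau\geq-a-1$.

Let $\delta>0$. Apply Theorem~\ref{thm:impl}\eqref{i:gate} to a compact neighborhood of $\rho([0,1])$ in $A$. Increase $N$ so that $|\rho(\tau)|<\delta$ for $\tau\geq N$ and $|r^+(\tau)|<\delta$ for $\tau\leq-N$. Then:
\begin{itemize}
\item on $[0,N]$, the path $\rho_a$ converges to $\rho$;
\item on $[N,a-N]$, it stays in $B(0,\delta)$;
\item on $[a-N,a+1]$, it converges to $r^+|_{[-N-1,0]}$, by \eqref{eq:exit}.
\end{itemize}
Since $\delta$ is arbitrary, $\rho_a|_{[0,a+1]}$ converges to $\rho^*$.

Its lift under $\Psi_a$ starting at $G_a(y_a)+m$ lies in $\wt\Omega_a$ and converges to the lift of $\rho^*$. Translate it by $-m$. The remaining part of $\gamma$ is a compact subset of $\wt\Omega$, so a fixed neighborhood of it lies in $\wt\Omega_a$ for $a$ large. Append this part, together with two short segments that adjust its endpoints.
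\end{proof}

\subsection{Step 2, II: Reaching the end of the cylinder}

\begin{lemma}\label{lem:chain}
There is a constant $C$ such that, for all large $a$, some path $\Gamma_a\subset\wt\Omega_a$ starts at $y_a$, stays in the strip $|\Re w|\leq C$, and has imaginary part tending to $+\infty$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:impl}\eqref{i:h}, $h_a$ projects under $E$ to a map $\cH_a$ that is tangent to the identity at $0$ and converges to $\cH$ near $0$. In the coordinate $X$, the difference between the local inverses of $\cH_a$ and $\cH$ is holomorphic on $|X|\geq X_0$, including at infinity. By the maximum principle it tends to $0$ uniformly there. So for $a$ large, the local inverse of $\cH_a$ decreases $\Re X$ by at least $1/2$ on $\Pi$.

Its lift is a branch of $h_a^{-1}$ that maps $\wt\Pi$ into itself, and whose iterates tend to $+i\infty$ uniformly on compact subsets. Near $G^{n_0}(\gamma)$, this branch and $G_a$ both converge to $G$, so they coincide. We call it $G_a$ too.

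For $n\leq n_0$ the path $G_a^n(\gamma_a)$ converges to $G^n(\gamma)$. For $n\geq n_0$ it is therefore defined and contained in $\wt\Pi$. It lies in $\wt\Omega_a$ and joins $G_a^{n+1}(y_a)$ to $G_a^n(y_a)$. Let $\Gamma_a$ be the concatenation of these paths, each traversed backward. The first $n_0$ of them stay in a fixed bounded set, and the others in the half strip that contains $\wt\Pi$.
\end{proof}

\subsection{Step 2, III: From paths to rays}

We now prove Proposition~\ref{prop:step}. Increase $C$ so that it is an integer and also bounds $|\Re\wt r_a|$ on $[0,1]$. We choose constants in the following order.
\begin{itemize}
\item Take $\delta<\delta_0$ such that $\delta+C_0\delta^{c_0}<\epsilon$.
\item Take $s_1\in\,]0,1[$ such that $|R_{p/q,t}(s)|<\delta$ for $s\leq s_1$.
\item By continuity, take $\delta'<\delta$ such that $C_0\delta'^{\,c_0}<\epsilon$ and such that, for $a$ large and $|t'-t|\leq C_0\delta'^{\,c_0}$, we have $|R_{\alpha_a,t'}-R_{p/q,t}|<\epsilon$ on $[s_1,1]$.
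\item Take $N$ given by Theorem~\ref{thm:impl}\eqref{i:gate} for $\delta'$, and an integer $N'\geq N+C+1$ with $D^{-qN'}<s_1$.
\end{itemize}

Let $j$ be an integer with $N'\leq j\leq a-N'$. Follow $\wt r_a$ backward from $\wt r_a(-N')$ to $\wt r_a(-j)=y_a-j$, and then follow $\Gamma_a-j$. This path lies in $\wt\Omega_a$ and in the strip $N-a\leq\Re w\leq -N$. Let $\sigma_j$ be its image under $\Psi_a$. It lies in $\Omega_a\cap B(0,\delta')$, starts at $r_a(-N')$, and tends to $0$ by Theorem~\ref{thm:impl}\eqref{i:psi}.

Lemma~\ref{lem:lind} gives an angle $t_j$ whose ray lands on $0$. Since $\sigma_j$ starts on the ray of angle $t$, it also gives $|t_j-t|\leq C_0\delta'^{\,c_0}$. So $R_{\alpha_a,t_j}$ is $\epsilon$-close to $R_{p/q,t}$ on $[s_1,1]$.

Next, prolong $\sigma_j$ at its starting point along $r_a$, up to the potential $s_1$. The added piece covers a range of potentials that does not depend on $a$, so for $a$ large it lies in $B(0,\delta)$. The prolonged path defines the same angle $t_j$, and its lift has diameter at least $s_1$. By Lemma~\ref{lem:lind}, $|R_{\alpha_a,t_j}(s)|\leq C_0\delta^{c_0}$ for $s\leq s_1$. So the two rays are $\epsilon$-close on $]0,s_1]$ as well.

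Finally, $F_a^q$ maps the end of $\sigma_{j+1}$ to the end of $\sigma_j$, so $D^qt_{j+1}=t_j$. By Theorem~\ref{thm:folk} applied to $\alpha_a$, these angles have period $Q$ under multiplication by $D$. As $q$ is prime to $Q$, they also have period $Q$ under multiplication by $D^q$. Since $Q>a$, they are pairwise distinct. There are more than $a-2N'$ of them, which proves Proposition~\ref{prop:step}.\qed

\subsection{Conclusion}

\subsubsection{Landing}

Let $\epsilon_q=D^{-q}/10$. For a given $q$, there are finitely many choices of $p$, $p'/q'$ and $t$ in Proposition~\ref{prop:step}. So we can find $N(q)$ and $M(q)$ such that the proposition holds for all these choices, with $\epsilon=\epsilon_q$, $N=N(q)$ and all $a\geq M(q)$. We also require that $a\geq M(q)$ implies
\[a-N(q)\geq2,\qquad\frac{a-N(q)}{a+1}\geq1-2^{-q}.\]

Let $\alpha$ be as in the Main Theorem. All indices below are large. Let $T_n$ be the set of the $q_n$ angles whose rays land on $0$ for $F_{p_n/q_n}$. Its elements are at mutual distance more than $D^{-q_n}$. To each $t\in T_n$ we assign exactly $a_{n+1}-N(q_n)$ \emph{children} in $T_{n+1}$, given by the proposition. Different angles have different children.

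Consider a sequence $(t_n)_{n\geq m}$ in which each term is a child of the previous one. It converges to an angle $t$, with $|t-t_n|\leq2\epsilon_{q_n}$. Extend the ray $R_{p_n/q_n,t_n}$ continuously to $[0,1]$ by giving it the value $0$ at $s=0$. These maps form a uniformly Cauchy sequence. On $]0,1]$ they converge pointwise to $R_{\alpha,t}$. Hence
\[R_{\alpha,t}(s)\longrightarrow0\quad\text{as }s\to0 .\]
In particular $0$ is in the Julia set of $F_\alpha$, so it is a Cremer point.

Two such sequences that differ at index $n$ have distinct limits, because $4\epsilon_{q_n}<D^{-q_n}$. Every angle has at least two children. So the set $S_m$ of all limits of sequences starting in $T_m$ is a Cantor set. This proves point~\eqref{m:1}.

The children of the angles of $T_n$ carry a $\nu_{n+1}$-mass at least $1-2^{-q_n}$, evenly shared among their parents, and each child is $\epsilon_{q_n}$-close to its parent. So $(\nu_n)$ is a Cauchy sequence for the Wasserstein distance. Let $\nu$ be its limit. For $n\geq m$, the descendants of $T_m$ in $T_n$ have $\nu_n$-mass at least $1-2^{1-q_m}$, and lie within $2\epsilon_{q_n}$ of the compact set $S_m$. Therefore $\nu(S_m)\geq1-2^{1-q_m}$. Letting $m\to+\infty$ proves point~\eqref{m:2}.

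\subsubsection{Counting the components}

Write $F=F_\alpha$. A unicritical polynomial with a Cremer cycle has no bounded Fatou component, so its Julia set is $K_\alpha$ and has empty interior.

Fix $t=\lim t_n$ as above, and let $R_j$ be the ray of angle $D^jt$, for $j\geq0$. These rays land on $0$. They are distinct, because $F$ is injective near $0$ and no periodic ray lands there. For fixed $l$ and large $n$, the angles $t_n,Dt_n,\dots,D^lt_n$ are in the same cyclic order as $0,\alpha,\dots,l\alpha$. Passing to the limit, the rays $R_j$ are ordered like the points $j\alpha$ of $\R/\Z$.

A point $x\in K_\alpha\setminus\{0\}$ lies in one of the sectors cut out by $R_0,\dots,R_l$. This sector corresponds to a closed arc between two of the points $j\alpha$. As $l\to+\infty$, these arcs shrink to a point $\theta(x)\in\R/\Z$. The map $\theta$ is continuous, and it is constant on each component of $K_\alpha\setminus\{0\}$. It is enough to show that it takes uncountably many values.

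We use the following theorem of Pérez-Marco \cite[Theorems 1 and 2]{PM}. In any small disk around $0$ there is a full continuum $H$, with $0\in H\neq\{0\}$ and $F(H)=H$, such that $F$ induces on the circle of prime ends of the complement of $H$ an analytic diffeomorphism of rotation number $\alpha$. Clearly $H\subset K_\alpha$. We take the disk so small that $F$ is injective on it.

We claim that $\theta\circ F=\theta+\alpha$ on $H\setminus\{0\}$. Let $\Lambda=R_i\cup R_j\cup\{0\}$. The curve $F(\Lambda)$ contains no critical value, since the critical orbit is bounded and does not fall on $0$. So $F^{-1}(F(\Lambda))$ consists of $\Lambda$ and of disjoint curves through the other preimages of $0$. The connected set $H\cup\Lambda$ misses these other curves. Hence $H\setminus\{0\}$ lies in the two components of $\C\setminus F^{-1}(F(\Lambda))$ that are adjacent to $\Lambda$. The map $F$ sends each of them to the corresponding side of $F(\Lambda)$. The claim follows.

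Suppose that $\theta(H\setminus\{0\})$ is countable. By Baire's theorem, $\theta$ is constant on some non-empty relatively open subset $O$ of $H\setminus\{0\}$. By the claim, the sets $F^n(O)$ are pairwise disjoint. As $H$ has empty interior, $O$ has positive harmonic measure. So the prime ends whose radial limit is in $O$ form a wandering set of positive Lebesgue measure for the induced diffeomorphism. This is impossible, since a $C^2$ circle diffeomorphism with irrational rotation number is ergodic for the Lebesgue measure \cite[Chapter VII]{He}.

This proves point~\eqref{m:3} and ends the proof of the Main Theorem.\qed

\end{document}
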